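# Algebraic points of fixed degree and bounded height: Schmidt's problem over ℚ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula, with a power-saving error term, for the number of points of degree $d\ge3$ and bounded height in $\mathbb P^n(\overline{\mathbb Q})$ when $2\le n\le d$. This settles the remaining cases of Schmidt's counting problem over $\mathbb Q$. For $n<d$, almost all points lie on rational lines. For $n=d$, a proportion strictly between $0$ and $1$ do. We also find the asymptotic number of cubic points of $\mathbb P^2$ that lie on no rational line.

## 1. Introduction

Let $H$ be the absolute multiplicative Weil height on $\mathbb P^n(\overline{\mathbb Q})$. For a point $P$ of degree $d=[\mathbb Q(P):\mathbb Q]$, put $\mathcal H(P)=H(P)^d$. By Northcott's theorem,
$$N_{n,d}(B)=\#\{P\in\mathbb P^n(\overline{\mathbb Q}) : [\mathbb Q(P):\mathbb Q]=d,\ \mathcal H(P)\le B\}$$
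is finite. The problem of finding its asymptotic behaviour goes back to Schmidt [S1].

### Previous results

| Range | Result |
|---|---|
| $d=1$ | asymptotic formula (classical; Schanuel [Sc] over number fields) |
| $d=2$ | asymptotic formula (Schmidt [S2]) |
| $n=1$ | asymptotic formula (Masser–Vaaler [MV]) |
| $n>d\ge3$ | asymptotic formula (Gao [Ga]) |
| $(n,d)=(2,3)$ | rational lines dominate; the other points number $O(B^{3+\varepsilon})$ (Guignard [Gu, Theorem 1.2.3]) |
| other $2\le n\le d$, $d\geq 3$ | order of magnitude $N_{n,d}(B)\asymp B^{d+1}$ (Gao [Ga]) |

Widmer [W1] and Guignard [Gu] also treat general base fields when $n$ is large enough in terms of $d$. See [W1], [ESZ] and [A1] for accounts of the problem. To my knowledge, no asymptotic formula was known for any pair in the last row, for instance for quartic points in the plane.

### New results

Number fields are taken inside $\overline{\mathbb Q}\subset\mathbb C$, so distinct conjugate fields are counted separately. Write $D_K$ for the absolute value of the discriminant. In standard notation, Schanuel's constant is
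$$S_K(n)=\frac{h_KR_K}{w_K\zeta_K(n+1)}\left(\frac{2^{r_1}(2\pi)^{r_2}}{\sqrt{D_K}}\right)^{n+1}(n+1)^{r_1+r_2-1}.$$
For $n\ge d\ge 3$, put $S(n,d)=\sum_{[K:\mathbb Q]=d}S_K(n)$.

Let $\ell\subset\mathbb P^n$ be a rational line, that is, a line defined over $\mathbb Q$. Let $\mathbf a,\mathbf b$ be a basis of the lattice of all integer vectors in the corresponding plane. For a real binary form $f=\prod_i(x_iU+y_iV)$, factored over $\mathbb C$, put
$$M_\ell(f)=\prod_i\|x_i\mathbf a+y_i\mathbf b\|_\infty .$$
Let $\omega_\ell$ be the volume of $\{f:M_\ell(f)\le1\}$ in the space $\mathbb R^{d+1}$ of forms of degree $d$. It does not depend on the basis. For $2\le n\le d$ and $d\geq 3$, put
$$L(n,d)=\frac{d}{2\zeta(d+1)}\sum_\ell\omega_\ell .$$
Both series have positive terms, and we show below that they converge.

Call a point **linear** if it lies on a rational line, and **nonlinear** otherwise.

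**Theorem 1.** *Let $d\ge3$, $n\ge2$ and $\delta=1/(176d^{11})$.*

*(a) If $n<d$, then*
$$N_{n,d}(B)=L(n,d)B^{d+1}+O(B^{d+1-\delta}),$$
*and only $O(B^{d+1-\delta})$ of these points are nonlinear.*

*(b) If $n=d$, then*
$$N_{d,d}(B)=\bigl(L(d,d)+S(d,d)\bigr)B^{d+1}+O(B^{d+1-\delta}).$$
*The two constants come from the linear and the nonlinear points respectively.*

*(c) If $n>d$, then $N_{n,d}(B)=S(n,d)B^{n+1}+O(B^{n+1-\delta})$.*

Parts (a) and (b) are new, apart from Guignard's case $(2,3)$. The asymptotic in (c) is Gao's, and is included because it follows with no extra work. Together with [Sc], [S2] and [MV], Theorem 1 gives an asymptotic formula for every pair $(n,d)$.

Our second theorem replaces Guignard's upper bound by an asymptotic formula. Put
$$E(x)=1+2x+5x^2+6x^3+5x^4+2x^5+x^6,\qquad \mathfrak S=\prod_p(1-p^{-1})^2E(p^{-1}).$$

**Theorem 2.** *The number of nonlinear cubic points $P\in\mathbb P^2$ with $\mathcal H(P)\le B$ is asymptotic to*
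$$72(4+\pi^2)\,\mathfrak S\,B^3\log B .$$

Since $p^6E(1/p)=\#\mathrm{Hilb}^3(\mathbb P^2)(\mathbb F_p)$, the growth rate and the Euler product are those of the Manin–Peyre conjecture for the Hilbert scheme of three points in the plane.

### Method

The strategy resembles that of Shankar and Thorne [ST]. They write the discriminant of a cubic field as $\mathrm D\mathrm F^2$ and count in two ways, with one factor or the other held fixed. They sum each count uniformly, and control what remains by a tail estimate for large $\mathrm F$. Depending on the ordering, the answer is a product of local densities, a convergent sum of residues, or a balanced count with an extra logarithm.

We attach to each point $P$ integral binary forms $f$ with $|\Delta(f)|=D_Km^2$, where $K=\mathbb Q(P)$. There are again two counts:

- When $D_K$ is small, we fix $K$ and sum Schanuel's theorem. This gives $S(n,d)$.
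- On a rational line, where $m$ is typically small, we count the forms directly and let $K$ vary. This gives $L(n,d)$.

The main new step, Proposition 6, shows that these counts miss almost nothing. For a nonlinear point, either a certain lattice is skew, which gives a saving by itself, or a third short vector forces $D_K$ to be unusually small for the size of $f$. In the second case we apply the tail estimate of Bhargava, Shankar and Wang [BSW]. Their estimate is proved over $\mathbb Q$, and we make no claim for other base fields.

Theorem 2 corresponds to the balanced case of [ST]: the sum of residues diverges logarithmically, and their mean is a product of local masses.

Throughout, $B\ge2$ and $d\ge3$. Implied constants may depend on $n$, $d$ and $\varepsilon$.

## 2. Results quoted for Theorem 1

Write binary forms as $f=\sum_i f_iU^{d-i}V^i$, and put $|f|=\max_i|f_i|$.

**(Q1) Lattice points in a ball** (standard; see [Ca]). A lattice with successive minima $\lambda_1,\dots,\lambda_k$ for a given norm has $O_k\bigl(\prod_i\max(1,t/\lambda_i)\bigr)$ points of norm at most $t$.

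**(Q2) Davenport's lemma** [Da], [BW]. Let $\mathcal R\subset\mathbb R^k$ be a bounded member of a fixed semialgebraic family. Then $\#(\mathcal R\cap\mathbb Z^k)=\operatorname{vol}\mathcal R+O(1+v)$. Here $v$ is the largest volume of a projection of $\mathcal R$ to a proper coordinate subspace, and the constant depends only on the family.

**(Q3) A uniform Schanuel theorem** (Widmer [W2, Theorem 3.1]). Uniformly over fields $K$ of degree $d$, and for $n\ge1$,
$$\#\{P\in\mathbb P^n:\mathbb Q(P)=K,\ \mathcal H(P)\le B\}=S_K(n)B^{n+1}+O(h_KR_KB^{n+1-1/d}).$$
We also use the classical bound $h_KR_K\ll D_K^{1/2+\varepsilon}$. It gives $S_K(n)\ll D_K^{-n/2+\varepsilon}$.

**(Q4) Schmidt's bound** [S3]. There are $O(Z^{(d+2)/4})$ fields of degree $d$ with $D_K\le Z$.

**(Q5) The tail estimate** [BSW, Theorem 5]. Let $\gamma=1/(88d^5)$ and $A,M\ge1$. The number of integral binary forms of degree $d$ with $|f|\le A$, such that $q^2\mid\Delta(f)$ for some squarefree $q>M$, is
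$$O\bigl(A^{d+1+\gamma}M^{-1/4}+A^{d+1-\gamma/d}\bigr).$$

The theorem in [BSW] treats "strong" and "weak" divisibility by $q^2$ separately. Each of its bounds is $O(A^{d+1+\gamma}M^{-1/2}+A^{d+1-\gamma/d})$. The statement above follows because the strong part or the weak part of $q$ exceeds $M^{1/2}$.

## 3. Forms that define a field of small discriminant

Put $\eta=\gamma/d=1/(88d^6)$.

**Lemma 3.** *Fix $C>0$. The number of irreducible integral binary forms of degree $d$ with $|f|\le A$, having a root that generates a field with $D_K\le CA^{2d-4}$, is $O_C(A^{d+1-\eta})$.*

Here and below, irreducible means irreducible over $\mathbb Q$.

*Proof.* We may assume that $A$ is large. The form $f$ defines an order of discriminant $\Delta(f)$ in $K$ (see [BSW, §1]). Hence $|\Delta(f)|=D_Km^2$ for a positive integer $m$. Writing the discriminant as a resultant gives
$$\Delta(f)=\pm d^df_0^{\,d-1}\prod_{i=1}^{d-1}(f_d-z_i),\tag{1}$$
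where $f_0\neq0$ and the $z_i$ depend only on $f_0,\dots,f_{d-1}$.

*Case 1: $|\Delta(f)|\le A^{2d-3}$.* By (1), $f_d$ lies within $A^{2-1/(d-1)}/|f_0|$ of some $z_i$. The number of such forms is therefore
$$\ll A^{d-1}\sum_{1\le|f_0|\le A}\left(1+\frac{A^{2-1/(d-1)}}{|f_0|}\right)\ll A^{d+1-1/d}.$$

For all other forms, $m\gg A^{1/2}$. Put $M=A^{8\gamma}$.

*Case 2: $\operatorname{rad}(m)>M$.* By (Q5) there are $O(A^{d+1-\eta})$ such forms.

*Case 3: $\operatorname{rad}(m)\le M$.* Every prime factor of $m$ is at most $M$. So $m$ has a divisor $q$ with $A^{1/3}<q\le A^{1/3}M\le A$. The number of $q\le A$ with a given radical $s$ is at most $A^\varepsilon\prod_{p\mid s}(p^\varepsilon-1)^{-1}\ll A^\varepsilon$. Thus there are $O(MA^\varepsilon)$ possible $q$.

We now bound the density of forms with $q\mid\Delta(f)$. If $f$ has coefficients in $\mathbb Z_p$, $f_0\ne0$ and $p^k\mid\Delta(f)$, then (1) gives
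$$|f_0|_p\,|f_d-z_i|_p\ll p^{-k/(d-1)}\quad\text{for some }i.$$
The forms with $p^k\mid f_0$ have measure $p^{-k}$. Each of the other $k$ values of $|f_0|_p$ occurs with measure at most $|f_0|_p$, and confines $f_d$ to a set of measure $O(p^{-k/(d-1)}/|f_0|_p)$. So the density at $p$ is $O(kp^{-k/(d-1)})$.

By the Chinese remainder theorem, the density modulo $q$ is $O(q^{-1/(d-1)+\varepsilon})$, and hence $O(q^{-1/d})$. Since $q\le A$, Case 3 contributes
$$\ll MA^\varepsilon\cdot A^{d+1-1/(3d)}\ll A^{d+1-\eta}.\qquad\square$$

A qualitative extension of (Q5) to non-squarefree moduli appears in [A2, Lemma 3.6].

## 4. The main estimate

### 4.1 The lattice of a point

The use of successive minima here follows Schmidt, Gao and Widmer; see [W2].

Let $P=(\alpha_0:\dots:\alpha_n)$ have degree $d$ and $\mathcal H(P)\le B$, with $\alpha_i\in K=\mathbb Q(P)$. Let $\sigma$ run over the $d$ embeddings $K\to\mathbb C$, and put
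$$I=\sum_i\alpha_i\mathcal O_K,\qquad t_\sigma=\max_i|\sigma\alpha_i|,\qquad \|x\|=\max_\sigma\frac{|\sigma x|}{t_\sigma}.$$
Then $\|\alpha_i\|\le1$ for all $i$, and
$$\mathcal H(P)=\frac{\prod_\sigma t_\sigma}{\mathrm N I}\le B.\tag{2}$$

Let $\lambda_1\le\dots\le\lambda_d$ be the successive minima of $I$ for this norm. They do not change when the coordinates are multiplied by an element of $K^\times$. Every nonzero $x\in I$ satisfies $\mathrm NI\le|\mathrm Nx|\le\|x\|^d\prod_\sigma t_\sigma$, so
$$B\lambda_1^d\ge1.\tag{3}$$

Choose linearly independent $v_1,\dots,v_d\in I$ with $\|v_i\|=\lambda_i$. Rescale the coordinates so that $v_1=1$. Let $j\ge2$ be least with $\mathbb Q(v_1,\dots,v_j)=K$. Since $v_1,\dots,v_{j-1}$ lie in a proper subfield, $j-1\le d/2$.

An element of $I$ of norm less than $\lambda_i$ lies in the $\mathbb Q$-span of $v_1,\dots,v_{i-1}$. Since the coordinates generate $K$, it follows that $\lambda_j\le1$. The point $P$ is nonlinear exactly when its coordinates span a $\mathbb Q$-space of dimension at least $3$. In that case $\lambda_3\le1$ as well.

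Put $W(P)=\prod_i\max(1,\lambda_i^{-1})$. Because $j-1\le d/2$,
$$W(P)\le\lambda_1^{-(j-1)}\lambda_j^{-(d-j+1)}\le(\lambda_1\lambda_j)^{-d/2}.\tag{4}$$

### 4.2 The forms attached to a point

The polynomial $\prod_{\sigma\ne\mathrm{id}}\sum_{i\le j}c_i(v_i-\sigma v_i)$ in the variables $c_i$ is nonzero and has degree $d-1$. So there are integers $0\le c_i<d$ such that $\theta=\sum_{i\le j}c_iv_i$ generates $K$. We have $\|\theta\|\ll\lambda_j$. Fix all these choices for each $P$.

The forms **attached** to $P$ are
$$f(U,V)=\frac1{\mathrm NI}\prod_\sigma\bigl(U+\sigma(\theta+c)V\bigr),\qquad c\in\mathbb Z,\quad 0\le c\le\lambda_j/\lambda_1.$$
They are irreducible and pairwise distinct, and there are at least $\lambda_j/\lambda_1$ of them. They are integral by Gauss's lemma, since $1$ and $\theta+c$ lie in $I$. From $1\le\lambda_1t_\sigma$, $|\sigma(\theta+c)|\ll\lambda_jt_\sigma$ and (2), we get
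$$|f_i|\ll B\lambda_1^{d-i}\lambda_j^{\,i}\qquad(0\le i\le d).\tag{5}$$

**Lemma 4.** *We have $D_K\ll(B\lambda_j^d)^{2d-2}$ and $D_K\ll\bigl(B\max(\lambda_j,\lambda_3)^d\bigr)^{2d-4}$.*

*Proof.* Suppose that $K$ has a $\mathbb Q$-basis $x_1,\dots,x_d$ in which each $x_i$ is a product of $k$ elements of $I$ of norm $O(\lambda)$. Then $x_i\in I^k$, so
$$D_K^{1/2}(\mathrm NI)^k\le|\det(\sigma x_i)|\ll\Bigl(\lambda^d\prod_\sigma t_\sigma\Bigr)^k.$$
By (2), $D_K\ll(B\lambda^d)^{2k}$. The monomials of degree $d-1$ in $1$ and $\theta$ give the first bound.

For the second, choose $z\in\{v_2,v_3\}$ outside the span of $1$ and $\theta$. Let $\mathcal V_k$ be the $\mathbb Q$-span of the monomials of degree $k$ in $1,\theta,z$. Then $\dim\mathcal V_1=3$ and $\mathcal V_k\subseteq\mathcal V_{k+1}$. If $\mathcal V_k=\mathcal V_{k+1}$, then $\mathcal V_k$ is stable under multiplication by $\theta$, so $\mathcal V_k=K$. Hence $\mathcal V_{d-2}=K$, and we may take $k=d-2$ and $\lambda=\max(\lambda_j,\lambda_3)$. $\square$

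**Lemma 5.** *Let $W\geq1$. A given form $f$ is attached to $O(B^\varepsilon W^{n+1})$ points $P$ with $\mathcal H(P)\le B$ and $W(P)\le W$.*

*Proof.* The form leaves at most $d$ choices for $K$. Since $1\in I$, the ideal $I^{-1}$ is integral, and its norm is $f_0\ll B$. The divisor bound leaves $O(B^\varepsilon)$ choices for $I$.

Next, $t_\sigma\ge1/\lambda_1\ge1$ and $\prod_\sigma t_\sigma\le B\,\mathrm NI\le B$. So each $t_\sigma$ lies in one of $O(\log B)$ dyadic intervals.

Fix $K$, $I$ and these intervals, and let $P_0$ be one of the points being counted with these data. Every other such point has all its coordinates in $I$, with norm at most $2$ for the norm of $P_0$. By (Q1) there are $O(W)$ possibilities for each coordinate. $\square$

### 4.3 Combining the estimates

Put $\kappa=\eta/(d^2+d+1)$.

**Proposition 6.** *Consider the points of degree $d$ in $\mathbb P^n$ with $\mathcal H(P)\le B$, and let $Z\ge1$.*

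*(a) If $2\le n<d$, the nonlinear points number $O(B^{d+1-\kappa+\varepsilon})$.*

*(b) If $n=d$, the nonlinear points with $D_{\mathbb Q(P)}>Z$ number $O(B^{d+1+\varepsilon}Z^{-\kappa/(2d-4)})$.*

*(c) If $n>d$, the points with $D_{\mathbb Q(P)}>Z$ number $O(B^{n+1+\varepsilon}Z^{-1/(4d-4)})$.*

*Proof.* Sort the points by $j$ and by the powers of two $s_1\le s_2\le1$ with $\lambda_1\in(s_1/2,s_1]$ and $\lambda_j\in(s_2/2,s_2]$. By (3) there are $O(\log^2B)$ classes. Put
$$Y=B(s_1s_2)^{d/2}\ge1.$$
By (3), each number $Bs_1^{d-i}s_2^i$ is at least $1$. Their product over $0\le i\le d$ is $Y^{d+1}$. So by (5), the points of one class have $O(Y^{d+1})$ attached forms in all.

Let $\mathcal E$ be a subset of one class on which $W(P)\le W$. Count the pairs consisting of a point of $\mathcal E$ and a form attached to it. Lemma 5 gives
$$\#\mathcal E\ll B^\varepsilon\,\frac{s_1}{s_2}\,Y^{d+1}W^{n+1}.\tag{6}$$
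By (4) we may always take $W\ll B/Y$.

For (c), this gives $O(B^{n+1+\varepsilon}Y^{-1})$ points per class. Since $Bs_2^d\le Y^2$, Lemma 4 shows that $D_K>Z$ forces $Y\gg Z^{1/(4d-4)}$. This proves (c).

Now let $n\le d$, and consider only nonlinear points. Subdivide the classes by the power of two $s_3\in[s_2,1]$ with $\max(\lambda_j,\lambda_3)\in(s_3/2,s_3]$. Let $\mathcal E$ be one of the $O(\log^3B)$ resulting classes, and put
$$A=Bs_3^d,\qquad \varrho=s_3/s_1.$$
Then $Y\le A\le B$ and $\varrho\ge1$. We bound $\#\mathcal E$ in two ways.

*First bound, for large $\varrho$.* If $j\ge3$, then $s_2=s_3$, so the factor $s_1/s_2$ in (6) equals $\varrho^{-1}$. If $j=2$, we may take
$$W\ll s_1^{-1}s_2^{-1}s_3^{-(d-2)}=\frac BY\left(\frac{s_1s_2}{s_3^2}\right)^{(d-2)/2}\le\frac BY\,\varrho^{-1/2}.$$
Since $n+1\ge2$ and $Y^{d-n}\le A^{d-n}$, in both cases (6) gives
$$\#\mathcal E\ll B^{n+1+\varepsilon}A^{d-n}\varrho^{-1}.\tag{7}$$

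*Second bound, for small $\varrho$.* By (5) and Lemma 4, every attached form has $|f|\ll A$ and defines a field with $D_K\ll A^{2d-4}$. By Lemma 3 there are $O(A^{d+1-\eta})$ such forms. Also $W(P)\ll s_1^{-d}=\varrho^dB/A$. Lemma 5 therefore gives
$$\#\mathcal E\ll B^{n+1+\varepsilon}A^{d-n-\eta}\varrho^{d(d+1)}.\tag{8}$$

Use (7) if $\varrho\ge A^\kappa$, and (8) otherwise. In both cases,
$$\#\mathcal E\ll B^{n+1+\varepsilon}A^{d-n-\kappa}.$$
If $n<d$, the exponent of $A$ is positive, and $A\le B$ gives (a). If $n=d$, Lemma 4 shows that $D_K>Z$ forces $A\gg Z^{1/(2d-4)}$, which gives (b). $\square$

## 5. Points on rational lines

On each line we count minimal polynomials, as Masser and Vaaler [MV] do for $\mathbb P^1$. The count must be uniform in the line.

**Proposition 7.** *Let $2\le n\le d$. The series $L(n,d)$ converges, and the number of linear points of degree $d$ with $\mathcal H(P)\le B$ is*
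$$L(n,d)B^{d+1}+O(B^d\log^2B).$$
*For each field $K$ of degree $d$, only $O(D_KB^3)$ of them have $\mathbb Q(P)=K$.*

*Proof.* Two distinct rational lines can meet only in a rational point. So each point being counted lies on exactly one rational line.

**Bases.** For each $\ell$, choose the basis $\mathbf a,\mathbf b$ to be reduced. Its Euclidean lengths then satisfy $1\le a\le b$, and $|\mathbf a\cdot\mathbf b|\le a^2/2$. Hence
$$\|x\mathbf a+y\mathbf b\|_\infty\asymp\max(a|x|,b|y|)\qquad(x,y\in\mathbb C).\tag{9}$$
So $M_\ell(g)$ is comparable to the Mahler measure of $g(aU,bV)$. For $g$ of degree $e\le d$, this gives
$$M_\ell(g)\asymp\max_i|g_i|a^{e-i}b^i.\tag{10}$$

Given $\mathbf a$, the vector $\mathbf b$ lies in a slab of width $a$. So the number of lines with $a$ and $b$ in given dyadic ranges is
$$O(a^{n+1}\cdot ab^n)=O(a^{n+2}b^n).\tag{11}$$
Put $\nu=d(d+1)/2$, and note that $\nu\ge2d$. By (10), $\omega_\ell\asymp(ab)^{-\nu}$. Together with (11), this shows that $\sum_\ell\omega_\ell$ converges.

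**One line.** Write a point of degree $d$ on $\ell$ as $P=x\mathbf a+y\mathbf b$ with $x,y\in K=\mathbb Q(P)$. Since $\mathbf a,\mathbf b$ extend to a basis of $\mathbb Z^{n+1}$, the coordinates of $P$ generate the ideal $J=x\mathcal O_K+y\mathcal O_K$. The form
$$f=(\mathrm NJ)^{-1}\prod_\sigma\bigl(\sigma(x)U+\sigma(y)V\bigr)$$
is integral, primitive and irreducible, and $\mathcal H(P)=M_\ell(f)$. Each pair $\pm f$ of such forms corresponds to exactly $d$ points.

Put $X_i=B/(a^{d-i}b^i)$, so that $X_0\ge\dots\ge X_d$. Put
$$T=X_d=B/b^d,\qquad \Pi=\prod_iX_i\asymp\omega_\ell B^{d+1}.$$
An irreducible form has $f_d\ne0$. By (10), the line carries no point being counted unless $T\ge c$, for some constant $c>0$. Assume that $T\ge c$.

For an integer $k\ge1$, consider the integral forms with $f_d\ne0$ and $M_\ell(f)\le B/k$. There are none unless $k\ll T$. In that range every $X_i/k$ is $\gg1$. The regions $M_\ell(f)\le B/k$ lie in one semialgebraic family, by the Tarski–Seidenberg theorem. So by (Q2) and (10), the number of these forms is
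$$\omega_\ell(B/k)^{d+1}+O(k^{-d}\Pi/T).$$
The error term also absorbs the removal of the forms with $f_d=0$. By Möbius inversion, the number of primitive forms with $f_d\ne0$ and $M_\ell(f)\le B$ is
$$\omega_\ell B^{d+1}/\zeta(d+1)+O(\Pi/T).$$

We next remove the reducible forms $f=gh$, where $g,h$ are integral of degrees $e$ and $d-e$, with $1\le e<d$. Both factors have nonzero last coefficient. Put $s=\sqrt{ab}$. By (10), $M_\ell(g)\gg b^e\ge s^e$, and there are $O(G^{e+1})$ such $g$ with $M_\ell(g)\le Gs^e$. The same holds for $h$, with $d-e$ in place of $e$.

Since $M_\ell$ is multiplicative, the reducible forms are covered by $O(\log B)$ pairs of bounds $G,G'\gg1$ with $GG'\asymp B/s^d$. Each pair contributes
$$\ll G^{e+1}G'^{\,d-e+1}\ll(B/s^d)^d=\Pi s^d/B\le\Pi/T.$$
Thus the number of points being counted on $\ell$ is
$$\frac{d\,\omega_\ell}{2\zeta(d+1)}B^{d+1}+O\bigl(a^{-\nu}b^{d-\nu}B^d\log B\bigr).$$

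**All lines.** We have $n+2-\nu<0$ and $n+d-\nu\le0$. In the sums below, $a$ and $b$ run over powers of two. By (11), the errors from the lines with $T\ge c$ total
$$\ll B^d\log B\sum_{a\le b\ll B^{1/d}}a^{n+2-\nu}b^{n+d-\nu}\ll B^d\log^2B.$$
The main terms of the lines with $T<c$ total
$$\ll B^{d+1}\sum_{b\gg B^{1/d}}\ \sum_{a\le b}a^{n+2-\nu}b^{n-\nu}\ll B^d.$$
This proves the asymptotic formula.

**A fixed field.** By (9), $\mathcal H(x:y)\ll\mathcal H(P)/a^d$. By (Q3) for $\mathbb P^1$, a line therefore carries $O(D_KB^2a^{-2d})$ of our points with $\mathbb Q(P)=K$. By (11), their total number is
$$\ll D_KB^2\sum_{a\le b\ll B^{1/d}}a^{n+2-2d}b^n\ll D_KB^3.\qquad\square$$

## 6. Proof of Theorem 1

Part (a) follows from Propositions 6(a) and 7, since $\kappa>\delta$.

Let $n\ge d$, and put $Z=B^{1/d^2}$. We have $n/2-(d+2)/4\ge1/4$. So by (Q3) and (Q4), the series $S(n,d)$ converges and
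$$\sum_{D_K>Z}S_K(n)\ll Z^{-1/5}.$$
By (Q4) we also have
$$\sum_{D_K\le Z}D_K\ll Z^{(d+6)/4}\le B^{3/(4d)}.\tag{12}$$
Summing (Q3) over $K$ now shows that the number of points with $D_{\mathbb Q(P)}\le Z$ is
$$S(n,d)B^{n+1}+O\bigl(B^{n+1-1/(5d^2)}\bigr).\tag{13}$$
For $n>d$, this and Proposition 6(c) prove (c).

Let $n=d$. By (12) and the last statement of Proposition 7, only $O(B^{3+3/(4d)})$ of the points in (13) are linear. So (13) also counts the nonlinear points with $D_{\mathbb Q(P)}\le Z$.

By Proposition 6(b), the remaining nonlinear points number $O(B^{d+1-\delta'+\varepsilon})$, where
$$\delta'=\frac{\kappa}{d^2(2d-4)}=\frac1{176\,d^8(d^2+d+1)(d-2)}>\delta.$$
Adding the linear points from Proposition 7 proves (b). $\square$

## 7. Cubic points in the plane

Now let $n=2$ and $d=3$. A cubic point is nonlinear exactly when its coordinates are linearly independent over $\mathbb Q$.

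We treat the two signatures separately. In this section, sums over $K$ run over cubic fields of one fixed signature, and $r=r_1+r_2-1$. Put $c_\infty=144$ for totally real fields and $c_\infty=36\pi^2$ for complex fields.

We quote two more results.

**(Q6) Cubic fields with given splitting** (Taniguchi–Thorne [TT, Theorem 1.3]). Let $q$ be squarefree, and prescribe a splitting type at each $p\mid q$. The number of isomorphism classes of cubic fields with the given signature, these splitting types, and $D_K\le Z$ is
$$\frac{c_0Z}{\zeta(3)}\prod_{p\mid q}\pi_p+O(Z^{5/6}q^2).$$
Here $c_0=1/12$ for totally real fields and $c_0=1/4$ for complex fields. For the types $(111)$, $(12)$, $(3)$, $(1^21)$, $(1^3)$, the number $(1+p^{-1}+p^{-2})\pi_p$ equals $\frac16$, $\frac12$, $\frac13$, $p^{-1}$, $p^{-2}$ respectively.

**(Q7) Prime sums for most fields** (Lemke Oliver–Thorner–Zaman [LTZ, Theorem 1.1]). Let $\chi_K(p)+1$ be the number of prime ideals of $K$ of norm $p$. There are constants $c,C>0$ such that, for large $Z$, all but $O(Z^{1/2})$ cubic fields with $D_K\le Z$ satisfy
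$$\sum_{p\le x}\chi_K(p)\ll xe^{-c\sqrt{\log x}}\qquad\text{for all }x\ge(\log Z)^C.$$

This is the cited theorem applied to the $S_3$-closures, whose discriminants are at most $Z^3$. The $O(Z^{1/2})$ cyclic cubic fields are included among the exceptions.

### 7.1 The mean of the residues

**Lemma 8.** *We have $\sum_{D_K\le Z}S_K(2)\sim c_\infty\mathfrak S\log Z$.*

*Proof.* Put $\phi(K)=\operatorname{Res}_{s=1}\zeta_K(s)/\zeta_K(3)$. The class number formula gives
$$S_K(2)=3^r\bigl(2^{r_1}(2\pi)^{r_2}\bigr)^2\,\phi(K)/D_K.\tag{14}$$
The numerical factor is $576$ for totally real fields and $48\pi^2$ for complex fields. By the prime ideal theorem, $\phi(K)=\prod_p\phi_p(K)$, where
$$\phi_p(K)=(1-p^{-1})\prod_{\mathfrak p\mid p}(1+\mathrm N\mathfrak p^{-1}+\mathrm N\mathfrak p^{-2})=1+\frac{\chi_K(p)}p+O(p^{-2}).$$

Let $y=(\log Z)^C$. By (Q7) and partial summation, $\prod_{p>y}\phi_p(K)=1+o(1)$ uniformly outside the exceptional fields. Both $\phi(K)$ and $\prod_{p\le y}\phi_p(K)$ are $O(Z^\varepsilon)$, so the exceptional fields are negligible. It therefore suffices to average $\prod_{p\le y}\phi_p(K)$.

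Write $\phi_p=1+g_p$, where $|g_p|\le C_1/p$. Expand the product as $\sum_qg_q$, where $q$ runs over squarefree integers with all prime factors at most $y$, and $g_q=\prod_{p\mid q}g_p$. By Rankin's trick with exponent $1/\log y$, the terms with $q>Z^{1/20}$ contribute at most
$$Z^{-1/(20\log y)}\prod_{p\le y}(1+eC_1/p)=o(1)$$
for each $K$.

For $q\le Z^{1/20}$, apply (Q6) to each of the $5^{\omega(q)}$ choices of splitting types. The total error is $O(Z^{5/6+1/10+\varepsilon})=o(Z)$.

Let $\bar g_p$ be the mean of $g_p$ for the probabilities $\pi_p$. With $u(x)=1+x+x^2$, direct expansion gives
$$\tfrac16u(x)^3+\tfrac12u(x)u(x^2)+\tfrac13u(x^3)+xu(x)^2+x^2u(x)=E(x).$$
Hence
$$1+\bar g_p=\frac{(1-p^{-1})^2E(p^{-1})}{1-p^{-3}}=1+O(p^{-2}).$$
So the mean of $\phi(K)$ tends to $\prod_p(1+\bar g_p)=\zeta(3)\mathfrak S$.

Each non-cyclic isomorphism class gives three fields. Thus $\sum_{D_K\le Z}\phi(K)\sim3c_0\mathfrak SZ$. The lemma follows from (14) by partial summation. $\square$

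### 7.2 A count for fields with discriminant up to $B^2$

Define the smoothed count
$$\widetilde N_K(B)=\sum_P\frac1{r!}\log^r\frac B{\mathcal H(P)},$$
where $P$ runs over the nonlinear points of $\mathbb P^2(K)$ with $\mathcal H(P)\le B$. By Lemma 4, it vanishes unless $D_K\ll B^2$.

**Lemma 9.** *Uniformly in $K$, we have $\widetilde N_K(B)\ll S_K(2)B^3$. If $D_K\le B^2$, then*
$$\widetilde N_K(B)=3^{-r}S_K(2)B^3+O\left(\frac{B^{3+\varepsilon}}{D_K}\Bigl(\frac{D_K}{B^2}\Bigr)^{1/8}\right).$$

*Proof.* **Unfolding.** Consider pairs $(I,t)$, where $I$ runs over representatives of the ideal classes and $t=(t_\sigma)$ satisfies
$$t_\sigma=t_{\bar\sigma}>0,\qquad \prod_\sigma t_\sigma=B\,\mathrm NI.$$
Let $\mathcal T$ be the space of these pairs modulo the action of units on $t$. Give it Lebesgue measure in any $r$ of the coordinates $[K_v:\mathbb R]\log t_v$, for $v\mid\infty$. Its total measure is $h_KR_K$.

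Each pair defines the norm $\|x\|=\max_\sigma|\sigma x|/t_\sigma$. The volume of the unit ball divided by the covolume of $I$ is
$$\Omega=2^{r_1}(2\pi)^{r_2}B/\sqrt{D_K}.$$
Let $G(I,t)$ count the $\mathbb Q$-linearly independent triples of elements of $I$ of norm at most $1$ that generate $I$ as an ideal.

A nonlinear point $P$ corresponds to one ideal $I$ and one orbit, under the units, of independent triples generating $I$. For a fixed triple $(\alpha_i)$ in that orbit, the conditions $t_\sigma\ge\max_i|\sigma\alpha_i|$ define a simplex of measure $\log^r(B/\mathcal H(P))/r!$. The simplex is empty if $\mathcal H(P)>B$. Unfolding the units gives
$$w_K\widetilde N_K(B)=\int_{\mathcal T}G.\tag{15}$$

**Counting triples.** Take any normed lattice of rank $3$, with minima $\lambda_i$ and volume ratio $\Omega'$. We claim that the number of independent triples in its unit ball is
$$\Omega'^{\,3}\bigl(1+O(\min(1,\lambda_3))\bigr).\tag{16}$$
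If $\lambda_3>1$ there are none, and (16) holds. Otherwise the lattice has a fundamental domain of diameter $O(\lambda_3)$, so the ball contains $\Omega'(1+O(\lambda_3))$ lattice points. By (Q1) and Minkowski's second theorem, a plane through $0$ contains $O(1/(\lambda_1\lambda_2))=O(\lambda_3\Omega')$ of them. So there are $O(\lambda_3\Omega'^{\,3})$ dependent triples, which proves (16).

For an integral ideal $\mathfrak a$, the lattice $\mathfrak aI$ has volume ratio $\Omega/\mathrm N\mathfrak a$, and $\lambda_3(\mathfrak aI)\le\mathrm N\mathfrak a\cdot\lambda_3(I)$. Since $\zeta_K(2)\ll1$, Möbius inversion over $\mathfrak a$ gives
$$G(I,t)=\Omega^3\left(\frac1{\zeta_K(3)}+O\bigl(\min(1,\lambda_3(I))\bigr)\right).\tag{17}$$
We have $h_KR_K\Omega^3/(w_K\zeta_K(3))=3^{-r}S_K(2)B^3$. So (15) and (17) give the upper bound and the stated main term.

**Skew lattices.** Suppose that $D_K\le B^2$, and put $s=(B^2/D_K)^{1/8}$. Let $\mathfrak d$ be the different of $K$. Under the trace pairing, the dual of $I$ is $I^{-1}\mathfrak d^{-1}$, and the dual norm is $\sum_\sigma t_\sigma|\sigma\xi|$.

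If $\lambda_3(I)>1/s$, then Mahler's transference theorem [Ca, Chapter VIII] gives a nonzero $\xi\in I^{-1}\mathfrak d^{-1}$ with $t_\sigma|\sigma\xi|\le6s$ for all $\sigma$. The ideal $\mathfrak n=\xi I\mathfrak d$ is integral, and
$$\mathrm N\mathfrak n\le Q:=(6s)^3D_K/B\ll B.$$
The ideal $\mathfrak n$ determines $I$, and determines $\xi$ up to units. Unfolding as before, the set of pairs with $\lambda_3(I)>1/s$ has measure at most
$$\sum_{\mathrm N\mathfrak n\le Q}\frac1{r!}\log^r\frac Q{\mathrm N\mathfrak n}\ll QB^\varepsilon.$$
The integral of the error term in (17) is therefore
$$\ll\Omega^3\left(\frac{h_KR_K}s+QB^\varepsilon\right)\ll\frac{B^{3+\varepsilon}}{D_K}\left(\frac1s+\frac{s^3\sqrt{D_K}}B\right)\ll\frac{B^{3+\varepsilon}}{sD_K}.\qquad\square$$

### 7.3 Proof of Theorem 2

Fix $0<\tau<1$. By (Q6) there are $O(Z)$ cubic fields with $D_K\le Z$. So the errors in Lemma 9, summed over $D_K\le B^{2-\tau}$, total $O(B^{3-\tau/8+\varepsilon})$. By Lemma 8, these fields contribute
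$$\bigl(3^{-r}(2-\tau)c_\infty\mathfrak S+o(1)\bigr)B^3\log B$$
to $\sum_K\widetilde N_K(B)$.

By Lemma 8 and the upper bound in Lemma 9, the fields with $B^{2-\tau}<D_K\ll B^2$ contribute $(O(\tau)+o(1))B^3\log B$. Letting $\tau\to0$ gives
$$\sum_K\widetilde N_K(B)\sim3^{-r}\cdot2c_\infty\mathfrak S\,B^3\log B.$$

It remains to remove the smoothing. The left side is the $r$-fold integral, with respect to $dB/B$, of the unweighted counting function. Suppose that $F$ is nondecreasing and that $F_1(B)=\int_0^BF(u)\,du/u\sim cB^3\log B$. For $h>0$,
$$\frac{F_1(B)-F_1(e^{-h}B)}h\le F(B)\le\frac{F_1(e^hB)-F_1(B)}h.$$
Letting $B\to\infty$ and then $h\to0$ gives $F(B)\sim3cB^3\log B$.

Applying this $r$ times, each signature contributes $(2c_\infty\mathfrak S+o(1))B^3\log B$ points. Finally, $2(144+36\pi^2)=72(4+\pi^2)$. $\square$
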